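\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Exact square function estimates for variable cones]{The exact order of square function estimates for constant and variable cones in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to constant factors and for all $4\le p\le\infty$, the loss in the $L^p$ square function estimate for Fourier integral operators with cinematic curvature in $2+1$ dimensions, and for the light cone in $\R^3$. At frequency $N$ it is $(\log N)^{1/4}$ for $p=4$, $N^{1/2-2/p}$ for $4<p<8$, $N^{1/4}(\log N)^{-1/8}$ for $p=8$, and $N^{1/4}$ for $p>8$. We deduce $L^4$ local smoothing with loss $(\log N)^{1/2}$ for all such operators.
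\end{abstract}

\maketitle

\section{Introduction}

For $0<\delta\le1/2$, denote by $\Gamma_\delta$ the $\delta$-neighborhood of the cone $\{(\xi,|\xi|):\xi\in\R^2,\ 1\le|\xi|\le2\}$, and cut it into sectors $\Theta$ of angle $\sim\delta^{1/2}$. Consider sums $f=\sum_\Theta f_\Theta$, where $\hat f_\Theta$ is supported in the part of $\Gamma_\delta$ within angle $2\delta^{1/2}$ of $\Theta$. (Any larger constant may replace $2$.) Let $\mathfrak S_p(\delta)$ be the best constant in
\[
\|f\|_p\le\mathfrak S_p(\delta)\|S_\delta f\|_p,\qquad S_\delta f=\Big(\sum_\Theta|f_\Theta|^2\Big)^{1/2}.
\]

Mockenhaupt \cite{M} proved $\mathfrak S_4(\delta)\lesssim\delta^{-\alpha-\epsilon}$ with $\alpha=1/8$. The exponent was lowered by Bourgain \cite{B}, Tao and Vargas \cite{TV}, and Garrig\'os and Seeger \cite{GS}, and J.~Lee \cite{L} reached $\alpha=1/16$ by a trilinear argument. Guth, Wang and Zhang \cite{GWZ} obtained $\alpha=0$. For the resulting bounds at other $p$, which are sharp up to $\delta^{-\epsilon}$, see Gan \cite{G}. Recently Cushman, Demeter and Wu \cite{CDW} showed that $\mathfrak S_4(\delta)\sim(\log1/\delta)^{1/4}$. Logarithmic bounds for round cones in higher dimensions are in \cite{T}.

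Our first result gives the order of $\mathfrak S_p(\delta)$ for every $p\ge4$. Put
\[
A_p(N)=\begin{cases}
(\log N)^{1/4},&p=4,\\
N^{1/2-2/p},&4<p<8,\\
N^{1/4}(\log N)^{-1/8},&p=8,\\
N^{1/4},&8<p\le\infty.
\end{cases}
\]

\begin{thm}\label{thm:flat}
For $4\le p\le\infty$ we have $\mathfrak S_p(\delta)\sim A_p(1/\delta)$.
\end{thm}

The case $p=4$ is the theorem of \cite{CDW}, and the upper bound for $p>8$ is the Cauchy--Schwarz inequality. For $4<p<8$ the factor $\delta^{-\epsilon}$ is removed, and at $p=8$ it is replaced by a negative power of the logarithm.

Our main result is that the same orders hold when the cone varies from point to point. Let $B\subset\R^3$ be a ball and let $\Phi(z,\theta)$ be real and smooth near $\overline{2B}\times[-1,2]$. Primes on $\Phi$ denote derivatives in $\theta$. We assume that
\begin{equation}\label{cin}
\det(\nabla_z\Phi,\nabla_z\Phi',\nabla_z\Phi'')\ne0
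\end{equation}
everywhere. This is Sogge's cinematic curvature condition for the homogeneous phase $\xi_1\Phi(z,\xi_2/\xi_1)$, see \cite{MSS,BHS}. The light cone corresponds to $\Phi=z\cdot n(\theta)$ with $n(\theta)=(1,\theta,\sqrt{1+\theta^2})$.

For $N\ge2$ let $\mathbf T_N=N^{-1/2}\Z\cap[0,1]$, and let $f=\sum_{\theta\in\mathbf T_N}f_\theta$, where the $f_\theta$ are Schwartz functions on $\R^2$ with
\[
\supp\hat f_\theta\subset\{\xi:N\le\xi_1\le2N,\ |\xi_2/\xi_1-\theta|\le N^{-1/2}\}.
\]
Define
\[
Uf(z)=\frac1{(2\pi)^2}\int e^{i\xi_1\Phi(z,\xi_2/\xi_1)}\hat f(\xi)\,d\xi,\qquad Sf=\Big(\sum_\theta|Uf_\theta|^2\Big)^{1/2}.
\]

\begin{thm}\label{thm:var}
Assume \eqref{cin}. For $4\le p\le\infty$ and every $m\ge1$,
\begin{equation}\label{main}
\|Uf\|_{L^p(B)}\lesssim A_p(N)\|Sf\|_{L^p(2B)}+N^{-m}\sum_\theta\|f_\theta\|_2 .
\end{equation}
This is sharp for every $\Phi$: on any sufficiently small ball concentric with $B$, the estimate fails if $A_p(N)$ is replaced by $o(A_p(N))$.
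\end{thm}

Gao, Liu, Miao and Xi \cite{GLMX} proved the $L^4$ estimate with $N^\epsilon$ in place of $(\log N)^{1/4}$, by adapting the induction on scales of \cite{GWZ}. We follow \cite{CDW} instead. Three ideas are taken from that paper: only quadruples of sectors with alternating signs interact, this gives an $L^2$ identity for an antisymmetric quadratic expression, and $|f|^2$ can be recovered from that expression by modulations and a dyadic decomposition of the gaps.

In \cite{CDW} these steps rest on disjointness of Fourier supports, which is lost for variable cones. Our substitute is Lemma \ref{lem:nonstat}. We integrate by parts along the curves on which the phases of two of the four sectors are constant, and the resulting errors are small enough to be summed without loss. For $p>4$ we sort wave packets by height, as in Wolff \cite{W}, and show that few dyadic gaps matter for each height. The gain at $p=8$ comes from averaging the resulting estimate over all coarser decompositions into sectors.

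We also obtain a local smoothing estimate. Let $a(z,\xi)$ be supported where $z\in B$, $N\le\xi_1\le2N$ and $1/4\le\xi_2/\xi_1\le3/4$, with $|\partial_z^\alpha\partial_\xi^\beta a|\le C_{\alpha,\beta}N^{-|\beta|}$. Let $U_a$ be the operator $U$ with the amplitude $a$ inserted.

\begin{thm}\label{thm:ls}
If \eqref{cin} holds, then $\|U_af\|_{L^4(\R^3)}\lesssim(\log N)^{1/2}\|f\|_{L^4(\R^2)}$ for all Schwartz functions $f$.
\end{thm}

On a compact Riemannian surface $M$ without boundary, the wave propagator is locally a finite sum of operators with such phases, up to a smoothing operator \cite{MSS,BHS}. So for $\beta\in C_c^\infty((0,\infty))$, Theorem \ref{thm:ls} gives
\[
\big\|e^{it\sqrt{-\Delta}}\beta(\sqrt{-\Delta}/N)f\big\|_{L^4(M\times[1,2])}\lesssim(\log N)^{1/2}\|f\|_{L^4(M)}.
\]
The loss in \cite{GLMX} is $N^\epsilon$. The power $1/2$ is the one obtained in the Euclidean plane in OpenAI's proof of the local smoothing conjecture, see \cite[Theorem 1.2]{XW}.

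Two questions are not settled here. We do not determine the order of the square function constant for $2<p<4$. We also do not know whether the power in Theorem \ref{thm:ls} can be lowered to $1/4$, the value required by the focusing example.

We write $X\lesssim Y$ for $X\le CY$, and $X\sim Y$ if also $Y\lesssim X$. Constants may depend on $p$, $m$, $B$, the bounds for $a$, a lower bound for the absolute value of the determinant in \eqref{cin}, and finitely many derivatives of $\Phi$. They do not depend on $N$ or on the functions. We may and do assume that $N$ is large. We put $w=N^{-1/2}$, $\jb Y=1+|Y|$, and $D_\sigma y=(\sigma^{-2}y_1,\sigma^{-1}y_2)$ for $y\in\R^2$.

\section{Reduction to an estimate for packets}

Set
\[
y_\theta(z)=(\Phi,\Phi')(z,\theta),\qquad\kappa_\theta(z)=(\Phi,\Phi',\Phi'')(z,\theta),\qquad Y_\theta=D_wy_\theta .
\]
By \eqref{cin}, $\kappa_\theta$ is a local diffeomorphism with bounds uniform in $\theta$. In particular,
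\begin{equation}\label{push}
\int_{2B}g(y_\theta(z))\,dz\lesssim\int_{\R^2}g\qquad(g\ge0).
\end{equation}

Fix a constant $C_0\ge2$. A \emph{profile} is a smooth function $F(z,Y)$ on $\R^3\times\R^2$ which is compactly supported in $2B$ as a function of $z$, and whose Fourier transform in $Y$ is smooth and supported in $[C_0^{-1},C_0]\times[-C_0,C_0]$. The associated \emph{packet} in direction $\theta$ is $u_\theta(z)=F(z,Y_\theta(z))$. We measure profiles by
\[
F^*(Y)=\sup_{z,\,Y',\,|\alpha|\le4}\frac{|\partial_z^\alpha F(z,Y')|}{\jb{Y-Y'}^3},\qquad[F]_p^p=N^{-3/2}\int_{\R^2}(F^*)^p .
\]
Note that $F^*(Y')\le\jb{Y-Y'}^3F^*(Y)$, and that \eqref{push} gives
\begin{equation}\label{star}
\|F^*\circ Y_\theta\|_{L^p(2B)}\lesssim[F]_p .
\end{equation}

For $4\le p<\infty$ let $r=4p/(p+4)$, so that $2\le r<p$. Put $E_4(N)=(\log N)^{1/4}$ and $E_p(N)=N^{1/2-2/p}$ for $p>4$. The following estimate is proved in Section \ref{sec:proof}.

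\begin{prop}\label{prop:packet}
Let $u_\theta$, $\theta\in\mathbf T_N$, be packets with profiles $F_\theta$. For $4\le p<\infty$,
\[
\Big\|\sum_\theta u_\theta\Big\|_p^p\lesssim E_p(N)^p\Big(\int\Big(\sum_\theta|u_\theta|^r\Big)^{p/r}+\sum_\theta[F_\theta]_p^p\Big),
\]
where the constant also depends on $C_0$.
\end{prop}

In our two settings the last sum can be removed.

\begin{prop}\label{prop:red}
Proposition \ref{prop:packet} implies that for $4\le p<\infty$ and every $m$,
\begin{align}
\Big\|\sum_\Theta f_\Theta\Big\|_p&\lesssim E_p(1/\delta)\Big\|\Big(\sum_\Theta|f_\Theta|^r\Big)^{1/r}\Big\|_p,\label{rflat}\\
\|Uf\|_{L^p(B)}&\lesssim E_p(N)\Big\|\Big(\sum_\theta|Uf_\theta|^r\Big)^{1/r}\Big\|_{L^p(2B)}+N^{-m}\sum_\theta\|f_\theta\|_2.\label{rvar}
\end{align}
\end{prop}

\begin{proof}
For \eqref{rflat}, let $N=1/\delta$, $\Phi=z\cdot n(\theta)$, and let $B$ be the unit ball. We dilate frequencies by $N$, split the sectors into $O(1)$ families, and rotate. Then we may assume that the sectors correspond to distinct $\theta\in\mathbf T_N$, and that $\hat f_\Theta$ is supported on
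\[
\{N\eta_1n(\theta)+N^{1/2}\eta_2n'(\theta)+\eta_3n''(\theta):\ \eta_1\sim1,\ |\eta_2|+|\eta_3|\lesssim1\}.
\]
Let $\varphi$ be a Schwartz function with compact Fourier support and $|\varphi|\ge1$ on $B$, and let $\chi\in C_c^\infty(2B)$ equal $1$ on $B$. Then $\varphi f_\Theta=G(Y_\theta(z),z\cdot n''(\theta))$, where $\hat G$ is supported in a fixed box with $\eta_1\sim1$. So $\chi\varphi f_\Theta$ is a packet with profile $F=\chi(z)G(Y,z\cdot n''(\theta))$. Since $G$ is reproduced by convolution with a fixed Schwartz function,
\[
F^*(Y)\lesssim\iint|G(Y',s)|\jb{Y-Y'}^{-3}\jb s^{-2}\,dY'ds,
\]
and hence $[F]_p\lesssim\|\varphi f_\Theta\|_p$. Proposition \ref{prop:packet} and $r\le p$ give
\[
\int_B\Big|\sum f_\Theta\Big|^p\lesssim E_p(N)^p\int|\varphi|^p\Big(\sum|f_\Theta|^r\Big)^{p/r}.
\]
Summing over translates proves \eqref{rflat}.

For \eqref{rvar}, put $\iota_\theta x=(x_1+\theta x_2,x_2)$ and write $f_\theta(x)=G_\theta(D_w\iota_\theta x)$. Then $\hat G_\theta$ is supported in $[1,2]\times[-2,2]$. If $\xi=(N\eta_1,N\theta\eta_1+N^{1/2}\eta_2)$, Taylor's formula gives
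\[
\xi_1\Phi(z,\xi_2/\xi_1)=\eta\cdot Y_\theta(z)+R_\theta(z,\eta),
\]
where $R_\theta$ is bounded in $C^\infty$ for $\eta_1\sim1$, $|\eta_2|\lesssim1$. Thus, with $D$ the Fourier multiplier variable dual to $Y$,
\begin{equation}\label{rep}
Uf_\theta(z)=\big(e^{iR_\theta(z,D)}G_\theta\big)(Y_\theta(z)).
\end{equation}

Cover $B$ by $O(1)$ balls $B_1$ of small fixed radius. For each $B_1$ and $\theta$ there are a disc $P$ and an interval $I$, both of size $\sim1$, such that $\kappa_\theta(2B_1)\subset P\times I$ and $\kappa_\theta$ has an inverse from $4P\times I$ into $2B$ with uniform bounds. Let $\zeta_1\in C_c^\infty(3P)$ equal $1$ on $2P$, and let $\zeta_2\in C_c^\infty((1/2,3)\times(-3,3))$ equal $1$ on $[1,2]\times[-2,2]$. Put $\zeta=\zeta_1\circ D_w^{-1}$. We claim that
\begin{equation}\label{ell}
N^{-3/(2p)}\|\zeta G_\theta\|_p\lesssim\|Uf_\theta\|_{L^p(2B)}+N^{-m}\|f_\theta\|_2 .
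\end{equation}

For a symbol $e(y,\eta)$ in a bounded subset of $C_c^\infty$, let $\mathrm{Op}(e)=e(D_w^{-1}Y,D)$. Its kernel is $O(\jb{Y-Y'}^{-3})$, so it is bounded on $L^p$. For $s\in I$ let $e_s$ be $\exp(iR_\theta(\kappa_\theta^{-1}(y,s),\eta))$ multiplied by cutoffs in $y\in4P$ and in $\eta$, equal to $1$ near the supports of $\zeta_1$ and $\zeta_2$. By \eqref{rep},
\[
N^{-3/2}\int_I\|\mathrm{Op}(e_s)G_\theta\|_p^p\,ds\lesssim\|Uf_\theta\|_{L^p(2B)}^p .
\]
We have $|e_s|=1$ near the support of $\zeta_1(y)\zeta_2(\eta)$, and each $Y$-derivative of a symbol gains a factor $w$. So the usual parametrix construction gives symbols $\tilde e_s$, bounded in $C_c^\infty$, with
\[
\mathrm{Op}(\tilde e_s)\mathrm{Op}(e_s)=\mathrm{Op}(\zeta_1\zeta_2)
\]
up to an operator with kernel $O(N^{-m-1}\jb{Y-Y'}^{-3})$. Since $\|G_\theta\|_p\lesssim N^{3/4}\|f_\theta\|_2$, this proves \eqref{ell}.

Take $\chi\in C_c^\infty(2B_1)$ equal to $1$ on $B_1$, and let $u_\theta$ be the packet with profile $F_\theta=\chi(z)e^{iR_\theta(z,D)}\zeta_2(D)(\zeta G_\theta)$. Then $[F_\theta]_p$ is bounded by a constant times the left side of \eqref{ell}. For $z\in2B_1$, the point $Y_\theta(z)$ is at distance $\gtrsim N^{1/2}$ from $\supp(1-\zeta)$. Hence $u_\theta=\chi Uf_\theta+O(N^{-m-1}\|f_\theta\|_2)$. Since $m$ is arbitrary, Proposition \ref{prop:packet} now gives \eqref{rvar}.
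\end{proof}

\section{Quadrilinear estimates}\label{sec:quad}

Let $\epsilon_0$ be a small constant and $K$ a large integer, depending on $\Phi$ and $C_0$. We split $\mathbf T_N$ into $O(1)$ progressions $\theta_j=\theta_0+jKw$, each contained in an interval of length $\epsilon_0$. In this section we work with one progression and write $u_j,F_j,Y_j$ for $u_{\theta_j},F_{\theta_j},Y_{\theta_j}$. Put
\[
\Lambda(a,b,c,d)=\int u_a\overline{u_b}u_c\overline{u_d},\qquad V=\int\Big(\sum_j|u_j|^2\Big)^2+\sum_j[F_j]_4^4 .
\]

\begin{lem}\label{lem:nonstat}
There is a constant $K_1$ with the following property. Suppose that either
\begin{enumerate}
\item[(i)] $(a-b)(a-d)$ and $(c-b)(c-d)$ have nonnegative product and are not both zero, or
\item[(ii)] $|a-b|>K_1|c-d|$.
\end{enumerate}
If $\Delta$ is the diameter of $\{a,b,c,d\}$, then
\[
|\Lambda(a,b,c,d)|\lesssim\Delta^{-4}[F_a]_4[F_b]_4[F_c]_4[F_d]_4 .
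\]
The sum of $|\Lambda|$ over all such quadruples is $\lesssim\sum_j[F_j]_4^4$.
\end{lem}

\begin{proof}
Write $(j_1,\dots,j_4)=(a,b,c,d)$ and $(\varepsilon_1,\dots,\varepsilon_4)=(1,-1,1,-1)$. By Fourier inversion in $Y$, $\Lambda$ is an integral over $z$ and $\boldsymbol\eta=(\eta^1,\dots,\eta^4)$ with phase
\[
\Psi=\sum_i\varepsilon_i\,\eta^i\cdot Y_{j_i}(z).
\]
Below, each $\eta^i$ ranges over $[(2C_0)^{-1},2C_0]\times[-2C_0,2C_0]$.

Choose two entries $k,l$ of the quadruple, and put $q(j)=(j-k)(j-l)$ and $Q=\sum_i|q(j_i)|$. With brackets denoting divided differences in $\theta$, define
\[
v(z)=\nabla\Phi(z,\theta_k)\times\nabla\Phi[\theta_k,\theta_l](z).
\]
Newton's interpolation formula gives
\[
v\cdot\nabla\Phi(z,\theta)=(\theta-\theta_k)(\theta-\theta_l)\,\mathcal E(z,\theta),\qquad\mathcal E=v\cdot\nabla\Phi[\theta_k,\theta_l,\theta].
\]
The function $\mathcal E$ is bounded in $C^\infty$ and differs by $O(\epsilon_0)$ from half the determinant in \eqref{cin}. So for small $\epsilon_0$ it has constant sign and $|\mathcal E|\sim1$. Using this identity and its derivative in $\theta$, we get
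\begin{equation}\label{vpsi}
v\cdot\nabla\Psi=K^2\sum_i\varepsilon_i\eta^i_1\,q(j_i)\,\mathcal E(z,\theta_{j_i})+O(K\Delta).
\end{equation}
The error bound also holds for each derivative in $(z,\boldsymbol\eta)$, with constants independent of $K$.

We choose $k,l$ so that $Q\ge\Delta/2$ and the sum in \eqref{vpsi} has size $\gtrsim Q$. In case (i) take $(k,l)=(b,d)$. The two remaining terms do not have opposite signs, so there is no cancellation. If $j\notin\{b,d\}$, then $|q(j)|$ is at least half the diameter of $\{j,b,d\}$. Hence $Q\ge\Delta/2$.

In case (ii) write $\{a,b\}=\{a',b'\}$ with $L=|a'-d|\ge|b'-d|$, and take $(k,l)=(b',d)$. For $K_1\ge2$ we have $|c-d|\le|a-b|/2\le L$, so $\Delta\le2L$. Moreover,
\[
|q(a')|=|a-b|L,\qquad|q(c)|\le2|c-d|L\le2K_1^{-1}|q(a')| .
\]
So $Q\ge\Delta/2$, and the term of $a'$ dominates if $K_1$ is large.

Now fix $K$ large. Then $|v\cdot\nabla\Psi|\gtrsim Q$, and all derivatives of $v\cdot\nabla\Psi$ in $(z,\boldsymbol\eta)$ are $O(Q)$. Integrate by parts four times along $v$. This writes $\Lambda$ as $Q^{-4}$ times a sum of $O(1)$ integrals of the original form, in which each $F_{j_i}$ is replaced by some $\partial_z^{\alpha_i}F_{j_i}$ with $|\alpha_i|\le4$, and a factor $e(z,\boldsymbol\eta)$ bounded in $C^\infty$ is inserted. After cutting $e$ off outside the supports in $\boldsymbol\eta$, we have
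\[
e(z,\boldsymbol\eta)=\int_{\R^8}\check e(z,X)e^{i\sum_i\varepsilon_i\eta^i\cdot X^i}dX,\qquad|\check e(z,X)|\lesssim\jb X^{-21}.
\]
The $\boldsymbol\eta$-integrals now give the values $\partial_z^{\alpha_i}F_{j_i}(z,Y_{j_i}(z)+X^i)$ or their conjugates. These are at most $\jb X^3F_{j_i}^*(Y_{j_i}(z))$ in size. H\"older's inequality and \eqref{star} prove the first assertion.

A given index belongs to $O(2^{3s})$ quadruples with $\Delta\sim2^s$. So the second assertion follows from the arithmetic-geometric mean inequality.
\end{proof}

The next two lemmas are the argument of \cite{CDW}, with Lemma \ref{lem:nonstat} in place of exact orthogonality.

\begin{lem}\label{lem:area}
The function $\mathcal A=\sum_{a,b}\sgn(b-a)u_a\overline{u_b}$ satisfies $\|\mathcal A\|_2^2\lesssim V$.
\end{lem}

\begin{proof}
The function $\mathcal A$ is purely imaginary, and $\Lambda$ is symmetric in $b,d$. Hence
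\[
\|\mathcal A\|_2^2=-\frac12\sum_{a,b,c,d}\big[\sgn(b-a)\sgn(d-c)+\sgn(d-a)\sgn(b-c)\big]\Lambda(a,b,c,d).
\]
Let $q(j)=(j-b)(j-d)$. The product of the two terms in the bracket is $\sgn(q(a)q(c))$, so the bracket vanishes when $q(a)q(c)<0$. If $q(a)=q(c)=0$, then either $a=c$ and the bracket vanishes, or $\{a,c\}=\{b,d\}$ and $\Lambda=\int|u_a|^2|u_c|^2$. All other quadruples fall under Lemma \ref{lem:nonstat}(i).
\end{proof}

Take a smooth $\nu\ge0$ supported in $[1/2,2]$ with $\sum_{s\ge0}\nu(2^{-s}x)=1$ for $x\ge1$. Then
\begin{equation}\label{gaps}
\Big|\sum_ju_j\Big|^2=\sum_j|u_j|^2+2\operatorname{Re}\sum_{s\ge0}Z_s,\qquad Z_s=\sum_{a<b}\nu(2^{-s}(b-a))u_a\overline{u_b},
\end{equation}
and $Z_s=0$ unless $2^s\lesssim N^{1/2}$.

\begin{lem}\label{lem:gaps}
For every finite set $\mathcal S$ of nonnegative integers, $\|\sum_{s\in\mathcal S}Z_s\|_2^2\lesssim(\#\mathcal S)V$.
\end{lem}

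\begin{proof}
Write $\nu(x)=\int\check\nu(t)e^{itx}dt$. Let $\mathcal A_t$ be the function $\mathcal A$ formed from the packets $e^{-it2^{-s}j}u_j$, for which $V$ is unchanged. Then $Z_s=\int\check\nu(t)\mathcal A_t\,dt$, so $\|Z_s\|_2^2\lesssim V$ by Lemma \ref{lem:area}.

If $s-s'$ exceeds a suitable constant, every quadruple in $\int Z_s\overline{Z_{s'}}$ satisfies (ii) of Lemma \ref{lem:nonstat}. The coefficients of any one quadruple sum to at most $1$. So these pairs $(s,s')$ contribute $O(V)$ in total. The remaining $O(\#\mathcal S)$ pairs are handled by the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of Theorems \ref{thm:flat} and \ref{thm:var}.}\label{sec:proof}

We first prove Proposition \ref{prop:packet}, then treat $p\ge8$, and finally give the lower bounds. From now on $V$ is formed from all $\theta\in\mathbf T_N$, and $u=\sum_\theta u_\theta$.

\subsection{}
Applying \eqref{gaps} and Lemma \ref{lem:gaps} to each progression gives
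\begin{equation}\label{L4}
\|u\|_4^4\lesssim(\log N)V.
\end{equation}
This is Proposition \ref{prop:packet} for $p=4$. We also need the following refinement. If $|u_\theta|\le h$ for all $\theta$, then for all $\lambda>0$,
\begin{equation}\label{weak}
\lambda^4|\{|u|>\lambda\}|\lesssim\log(2+N^{1/2}h/\lambda)\,V.
\end{equation}
It is enough to prove this for one progression. In \eqref{gaps}, the diagonal and the terms with $s\le s_0$ contribute at most $C2^{s_0}N^{1/2}h^2$. If $\lambda^2<2CN^{1/2}h^2$, then \eqref{weak} follows from \eqref{L4}. Otherwise, take the largest $s_0\ge0$ with $C2^{s_0}N^{1/2}h^2\le\lambda^2/2$. Only $O(\log(2+N^{1/2}h/\lambda))$ values of $s$ remain, and \eqref{weak} follows from Lemma \ref{lem:gaps} and Chebyshev's inequality.

\subsection{}
Let $4<p<\infty$, and discard the profiles that vanish identically. Choose a Schwartz function $\psi\ge0$ on $\R^2$ with $\sum_{k\in\Z^2}\psi(Y-k)=1$ and with $\hat\psi$ supported in $|\eta|\le(2C_0)^{-1}$. For $h\in2^{\Z}$ put
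\[
\mathbf P_{\theta,h}=\{k\in\Z^2:h/2<F_\theta^*(k)\le h\},\qquad\psi_{\theta,h}(Y)=\sum_{k\in\mathbf P_{\theta,h}}\psi(Y-k).
\]
Then $F_{\theta,h}=F_\theta\psi_{\theta,h}$ is a profile, with $2C_0$ in place of $C_0$, and
\begin{equation}\label{piece}
F_{\theta,h}^*(Y)\lesssim h\sum_{k\in\mathbf P_{\theta,h}}\jb{Y-k}^{-3}\lesssim h .
\end{equation}
Let $u_{\theta,h}$ be the associated packets, let $u^h=\sum_\theta u_{\theta,h}$, and let $V_h$ be the corresponding quantity $V$. Thus $u=\sum_hu^h$ and $|u^h|\le C_1N^{1/2}h$.

Given $\lambda$, let $h_0\in2^{\Z}$ be maximal with $4C_1N^{1/2}h_0\le\lambda$. Then $\sum_{h\le h_0}|u^h|\le\lambda/2$. So wherever $|u|>\lambda$, we have $|u^{2^ih_0}|>\lambda/(4i^2)$ for some $i\ge1$. By \eqref{weak},
\[
\lambda^4|\{|u|>\lambda\}|\lesssim\sum_{i\ge1}i^9\,V_{2^ih_0}.
\]
Multiply by $\lambda^{p-5}$ and integrate. Since $\sum_ii^92^{-i(p-4)}<\infty$, we obtain
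\begin{equation}\label{sumh}
\|u\|_p^p\lesssim N^{p/2-2}\sum_hh^{p-4}V_h .
\end{equation}

We estimate the two parts of $V_h$. By \eqref{piece},
\[
\sum_hh^{p-4}[F_{\theta,h}]_4^4\lesssim N^{-3/2}\sum_hh^p\,\#\mathbf P_{\theta,h}\lesssim[F_\theta]_p^p .
\]
Next, $0\le\psi_{\theta,h}\le1$, and the rapid decay of $\psi$ gives $\sum_hh^{p/2-2}\psi_{\theta,h}\lesssim(F_\theta^*)^{p/2-2}$. Writing $u_\theta^*=F_\theta^*\circ Y_\theta$, we get
\begin{align*}
\sum_hh^{p-4}\Big(\sum_\theta|u_{\theta,h}|^2\Big)^2&\lesssim\Big(\sum_\theta|u_\theta|^2(u_\theta^*)^{p/2-2}\Big)^2\\
&\le\Big(\sum_\theta|u_\theta|^r\Big)^{4/r}\Big(\sum_\theta(u_\theta^*)^p\Big)^{1-4/p}\\
&\le\Big(\sum_\theta|u_\theta|^r\Big)^{p/r}+\sum_\theta(u_\theta^*)^p .
\end{align*}
Here we used H\"older's inequality with $\frac2r+\frac{p-4}{2p}=1$. Integrate over $2B$, apply \eqref{star}, and insert both bounds into \eqref{sumh}. This completes the proof of Proposition \ref{prop:packet}. Since $r\ge2$, Proposition \ref{prop:red} gives the upper bounds in both theorems for $4\le p<8$.

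\subsection{}
For $p>8$ the upper bounds follow from the Cauchy--Schwarz inequality. For $p=8$ we have $r=8/3$, and we exploit the fact that $r>2$. If $\tau$ runs over all dyadic intervals of integers, then
\begin{equation}\label{hardy}
\sum_\tau\Big((\#\tau)^{-1/2}\sum_{j\in\tau}|c_j|\Big)^r\lesssim\Big(\sum_j|c_j|^2\Big)^{r/2}.
\end{equation}
Inequalities of this kind are familiar from refined Strichartz estimates, see \cite{BV}. To prove \eqref{hardy}, let $\sum|c_j|^2=1$, write $k=\#\tau$, and split the inner sum at height $k^{-1/2}$. By H\"older's inequality, the small terms contribute at most
\[
\sum_j|c_j|^r\sum_{k\le|c_j|^{-2}}k^{r/2-1}\lesssim1,
\]
where $k$ is dyadic. Since $\ell^1\subset\ell^r$, the large terms contribute at most the $r$th power of $\sum_j|c_j|\sum_{k>|c_j|^{-2}}k^{-1/2}\lesssim1$.

Identify $\mathbf T_N$ with an interval of integers starting at $0$. Fix a dyadic $k\in[2,N^{1/4}]$, and put $f_\tau=\sum_{\theta\in\tau}f_\theta$ when $\#\tau=k$. Assume that $B$ is centered at $0$, and cover it by balls $z_0+k^{-2}B$, $z_0\in B$, whose doubles have bounded overlap. The phases
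\[
k^2\big(\Phi(z_0+k^{-2}z,\theta)-\Phi(z_0,\theta)\big)
\]
satisfy our hypotheses uniformly. Multiply $\hat f_\tau$ by $e^{i\xi_1\Phi(z_0,\xi_2/\xi_1)}$ and rescale $\xi$ by $k^2$. The result is an admissible decomposition at frequency $N/k^2\ge N^{1/2}$ for this phase. We apply \eqref{rvar} with a large $m$ and sum over $z_0$. Up to an error of the form in \eqref{main}, this gives
\[
\int_B|Uf|^8\lesssim N^2\int_{2B}\Big(\sum_{\#\tau=k}\big(k^{-1/2}|Uf_\tau|\big)^{8/3}\Big)^3 .
\]
The left side does not depend on $k$, and there are $\sim\log N$ values of $k$. Sum over them, use $\sum x_k^3\le(\sum x_k)^3$, and apply \eqref{hardy} pointwise. Up to the same kind of error,
\[
(\log N)\int_B|Uf|^8\lesssim N^2\int_{2B}(Sf)^8,
\]
which is \eqref{main} for $p=8$.

For Theorem \ref{thm:flat}, sums of $k$ consecutive $f_\Theta$ form an admissible decomposition for $\Gamma_{k^2\delta}$. The same argument applies, with \eqref{rflat} in place of \eqref{rvar}.

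\subsection{}
All the lower bounds come from a focusing wave. Let $B$ be centered at $0$. Multiplying $\hat f$ by a unimodular function, we may assume $\Phi(0,\cdot)=0$. If $B$ is small, the maps $\kappa_\theta$ are uniformly bi-Lipschitz on $2B$, and
\begin{equation}\label{size}
|\Phi|+|\Phi'|+|\Phi''|\sim|z|,\qquad|\partial_\theta^i\Phi|\le C_i|z| .
\end{equation}
Fix a short open interval $J\subset(0,1)$. Then for each $z\ne0$, one of $|\Phi|,|\Phi'|,|\Phi''|$ is $\sim|z|$ throughout $J$.

Take nonzero, nonnegative functions $\beta\in C_c^\infty((1,\sqrt2))$, $\gamma\in C_c^\infty(J)$ and $\pi_0\in C_c^\infty((-1,1))$, with $\sum_j\pi_0(\cdot-j)=1$ and with $\gamma=1$ on an interval $J_0$. Put
\[
\hat f_\theta(\xi)=\beta(\xi_1/N)\,\gamma(\xi_2/\xi_1)\,\pi_0\big(N^{1/2}(\xi_2/\xi_1-\theta)\big).
\]
Then
\begin{equation}\label{focus}
Uf(z)=\frac{N^2}{(2\pi)^2}\iint e^{iN\rho\Phi(z,\vartheta)}\rho\beta(\rho)\gamma(\vartheta)\,d\vartheta\,d\rho .
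\end{equation}
So $|Uf|\gtrsim N^2$ for $|z|\le c/N$, and $\|Uf\|_{L^p(B)}\gtrsim N^{2-3/p}$.

For $p=4$ we need more. Given $\vartheta_0\in J_0$, $|y|\le c/N$ and $C/N\le s\le c$, define $z\in B$ by $\kappa_{\vartheta_0}(z)=(y,0,s)$. By \eqref{size}, $\Phi(z,\cdot)/s$ is bounded in $C^\infty$ and has second derivative $\sim1$ on $J$. Its only critical point there is $\vartheta_0$. Stationary phase in \eqref{focus} gives $|Uf(z)|\gtrsim N^2(Ns)^{-1/2}$. The map $(y,\vartheta_0,s)\mapsto z$ is injective, and differentiating its definition shows that its Jacobian is $\sim s$. Hence
\begin{equation}\label{low4}
\|Uf\|_{L^4(B)}^4\gtrsim N^{-1}\int_{C/N}^cN^8(Ns)^{-2}s\,ds\gtrsim N^5\log N .
\end{equation}

We turn to $Sf$. By \eqref{rep}, $(Sf)^2\lesssim N^3H$, where $H=\sum_{\theta\in J\cap\mathbf T_N}\jb{Y_\theta}^{-L}$ and $L$ is as large as we wish. Fix $z\neq0$ and $\theta\in J\cap\mathbf T_N$, and write $Y=Y_\theta(z)$ and $t=|z|$. For $A\ge\jb Y$, the set $\Omega_A=\{\vartheta\in J:|\Phi(z,\vartheta)|\le A/N\}$ contains $\theta$. We claim that
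\begin{equation}\label{count}
\#(\Omega_A\cap\mathbf T_N)\lesssim1+\frac A{|Y_2|+t^{1/2}} .
\end{equation}
If $t\lesssim A/N$, the right side is $\gtrsim N^{1/2}$ and there is nothing to prove. This covers the case $|\Phi|\sim t$, so let $t\ge A/N$. If $|\Phi'|\sim t$ on $J$, then $\Omega_A$ is an interval of length $O(A/(Nt))$, and $N^{1/2}t\gtrsim|Y_2|+t^{1/2}$.

If $|\Phi''|\sim t$ on $J$, then $\Omega_A$ consists of at most two intervals of length $O((A/(Nt))^{1/2})$. This suffices unless $|Y_2|\gg(At)^{1/2}$. In that case, let $\vartheta_*$ minimize $|\Phi'|$ on $\bar J$. Integrating $2\Phi'\Phi''$ gives
\[
\Phi'(\vartheta)^2-\Phi'(\vartheta_*)^2\sim t\,|\Phi(\vartheta)-\Phi(\vartheta_*)|,
\]
so $\Phi'(\theta)^2\lesssim\Phi'(\vartheta)^2+tA/N$ on $\Omega_A$. Thus $|\Phi'|\gtrsim w|Y_2|$ on $\Omega_A$, and the two intervals have length $O(Aw/|Y_2|)$. This proves \eqref{count}.

Summing \eqref{count} over $A=2^i\jb Y$ with weights $2^{-iL}$, and using $H\lesssim N^{1/2}$, we find
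\[
H(z)\lesssim\jb Y\Big(1+\frac1{w+|Y_2|+|\Phi''(z,\theta)|^{1/2}}\Big).
\]
Write $H^{p/2}=\sum_\theta\jb{Y_\theta}^{-L}H^{p/2-1}$, and integrate each term in the coordinates $(Y_\theta,\Phi''(\cdot,\theta))$. For $4\le p<\infty$ this gives
\[
\|Sf\|_{L^p(2B)}^p\lesssim N^{3p/2-1}\int_0^1\frac{x^2\,dx}{(w+x)^{p/2-1}}\lesssim N^{3p/2-1}\cdot\begin{cases}1,&p<8,\\ \log N,&p=8,\\ N^{p/4-2},&p>8.\end{cases}
\]
Also $\|Sf\|_{L^\infty(2B)}\lesssim N^{7/4}$. Comparing with the lower bounds for $Uf$, we conclude that $\|Uf\|_{L^p(B)}\gtrsim A_p(N)\|Sf\|_{L^p(2B)}$ for $4\le p\le\infty$. The last term in \eqref{main} is negligible, because $\sum\|f_\theta\|_2\lesssim N^{5/4}$. Theorem \ref{thm:var} is proved.

For $\Phi=z\cdot n(\theta)$, the bounds \eqref{size} and the estimate for $H$ hold on all of $\R^3$, and $(Sf)^2\lesssim N^3\jb z^{C_L}H$. Multiply each $Uf_\theta$ by a fixed Schwartz function with small Fourier support which does not vanish on $\bar B$. After dilating by $N=1/\delta$ and grouping $O(1)$ terms for each $\Theta$, we get an admissible family for which the same bounds hold globally. This proves Theorem \ref{thm:flat}. \qed

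\section{Proof of Theorem \ref{thm:ls}.}

Let $\tilde\beta\in C_c^\infty((1/2,3))$ equal $1$ on $[1,2]$. Define $f_\theta=\pi_\theta(D)f$, where
\[
\pi_\theta(\xi)=\tilde\beta(\xi_1/N)\,\pi_0\big(N^{1/2}(\xi_2/\xi_1-\theta)\big).
\]
As in \eqref{rep}, $u_\theta=U_af_\theta$ is a packet with $[F_\theta]_4\lesssim\|f_\theta\|_4$, and $U_af=\sum u_\theta$. Interpolation between $L^2$ and $L^\infty$ gives $\sum\|f_\theta\|_4^4\lesssim\|f\|_4^4$. So by \eqref{L4} it remains to show that
\begin{equation}\label{kak}
\int_B\Big(\sum_\theta|u_\theta|^2\Big)^2\lesssim(\log N)\|f\|_4^4 .
\end{equation}
We may restrict $\theta$ to an interval of small length $\epsilon_0$. The main step is \eqref{env} below, a variable coefficient form of the Kakeya-type lemma of \cite{GWZ} with no loss.

\subsection{}
Let $\omega\ge0$ be a Schwartz function on $\R^2$ with compact Fourier support and $\omega\ge1$ on the unit disc. Put $\omega_w=w^{-3}\omega\circ D_w$. The multiplier in \eqref{rep} has a rapidly decreasing kernel, and $\jb\cdot^{-8}\lesssim\omega*\jb\cdot^{-8}$. So by the Cauchy--Schwarz inequality,
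\[
|u_\theta(z)|^2\lesssim\int\omega_w(y_\theta(z)-\iota_\theta x)\mu_\theta(x)\,dx,\qquad\mu_\theta=|f_\theta|^2*w^{-3}\jb{D_w\iota_\theta\,\cdot}^{-8}.
\]

Denote the variables dual to $y$ by $(\rho,\zeta)$. Take a smooth real function $g$ with $g(x)+g(-x)=1$ and $g(x)=0$ for $x\le-1$. Multiply $\hat\omega_w$ by $g(\zeta/(1+\rho^2)^{1/4})$ and by an even parabolic Littlewood--Paley partition of unity. This gives
\[
\omega_w=2\operatorname{Re}\sum_\sigma\omega^\sigma,
\]
where $\sigma$ runs over the $O(\log N)$ numbers $2^iw\le1$, $i\ge0$. The functions $\sigma^3\omega^\sigma\circ D_\sigma^{-1}$ are bounded in the Schwartz class, and on $\supp\hat\omega^\sigma$ we have
\begin{equation}\label{half}
1+|\rho|^{1/2}+|\zeta|\sim\sigma^{-1},\qquad\zeta\ge-1-|\rho|^{1/2}.
\end{equation}

Let $0\le\chi\in C_c^\infty(2B)$ equal $1$ on $B$. The left side of \eqref{kak} is at most a constant times
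\begin{equation}\label{dbl}
\sum_{\sigma\le\tilde\sigma}\sum_{\theta,\tilde\theta}\iint|\mathcal K|\,\mu_\theta(x)\mu_{\tilde\theta}(\tilde x)\,dx\,d\tilde x,
\end{equation}
where
\[
\mathcal K=\int\chi(z)\,\omega^\sigma(y_\theta(z)-\iota_\theta x)\,\overline{\omega^{\tilde\sigma}(y_{\tilde\theta}(z)-\iota_{\tilde\theta}\tilde x)}\,dz .
\]

\begin{lem}\label{lem:kernel}
Put $d=\tilde\theta-\theta$ and $W_{\theta,\sigma}(x)=\sigma^{-3}\jb{D_\sigma\iota_\theta x}^{-4}$. For $\sigma\le\tilde\sigma$,
\[
|\mathcal K|\lesssim(\sigma/\tilde\sigma)\jb{d/\tilde\sigma}^{-6}\,W_{\tilde\theta,\tilde\sigma}(\tilde x-x).
\]
\end{lem}

\begin{proof}
Expand both factors of $\mathcal K$ by Fourier inversion. By Taylor's formula, the phase in $z$ is
\[
(\rho,\zeta)\cdot y_\theta(z)-(\tilde\rho,\tilde\zeta)\cdot y_{\tilde\theta}(z)=\mathbf m\cdot\kappa_\theta(z)+O\big(|d|^3|\tilde\rho|+d^2|\tilde\zeta|\big),
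\]
where the error bound holds for each $z$-derivative, and
\[
\mathbf m=(m_0,m_1,m_2)=\big(\rho-\tilde\rho,\ \zeta-\tilde\zeta-d\tilde\rho,\ -d\tilde\zeta-\tfrac12d^2\tilde\rho\big).
\]
Observe that $dm_1-2m_2=d(\zeta+\tilde\zeta)$. The sign condition in \eqref{half} therefore gives
\[
|d|(|\zeta|+|\tilde\zeta|)\lesssim\jb{\mathbf m}+|d||\tilde\rho|^{1/2}.
\]
The formula for $m_2$ then gives $d^2|\tilde\rho|\lesssim\jb{\mathbf m}+|d||\tilde\rho|^{1/2}$. Consequently
\[
d^2|\tilde\rho|+|d|(|\zeta|+|\tilde\zeta|)\lesssim\jb{\mathbf m}.
\]
So the error in the phase is $O(\epsilon_0\jb{\mathbf m})$. By \eqref{cin} and nonstationary phase, the $z$-integral is $O(\jb{\mathbf m}^{-L-3})$ for every $L$.

The same inequality shows that $|d|/\sigma\lesssim\jb{\mathbf m}$ and $|d\tilde\rho|\lesssim\jb{\mathbf m}/\tilde\sigma$. The formulas for $m_0$ and $m_1$ then give $\tilde\sigma/\sigma\lesssim\jb{\mathbf m}$. We integrate $\jb{\mathbf m}^{-3}$ in $(\rho,\zeta)$, and then integrate over $\supp\hat\omega^{\tilde\sigma}$. This yields
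\begin{equation}\label{K1}
|\mathcal K|\lesssim\tilde\sigma^{-3}\Big(\frac\sigma{\tilde\sigma+|d|}\Big)^L .
\end{equation}

For a second bound, put $Y=D_\sigma(y_\theta(z)-\iota_\theta x)$ and $\tilde Y=D_{\tilde\sigma}(y_{\tilde\theta}(z)-\iota_{\tilde\theta}\tilde x)$. Since
\[
y_{\tilde\theta}(z)-\iota_{\tilde\theta}x=\big(\sigma^2Y_1+d\sigma Y_2+O(d^2),\ \sigma Y_2+O(|d|)\big),
\]
we have $\jb{D_{\tilde\sigma}\iota_{\tilde\theta}(\tilde x-x)}\lesssim\jb{d/\tilde\sigma}^2\jb Y\jb{\tilde Y}$. The integrand of $\mathcal K$ is $O(\sigma^{-3}\tilde\sigma^{-3}\jb Y^{-11}\jb{\tilde Y}^{-8})$. So \eqref{push} gives
\[
|\mathcal K|\lesssim\tilde\sigma^{-3}\jb{d/\tilde\sigma}^{16}\jb{D_{\tilde\sigma}\iota_{\tilde\theta}(\tilde x-x)}^{-8}.
\]
The lemma follows by taking the geometric mean of this and \eqref{K1} with $L=28$.
\end{proof}

\subsection{}
Insert Lemma \ref{lem:kernel} into \eqref{dbl}, sum over $\sigma\le\tilde\sigma$, and rename $\tilde\sigma$ as $\sigma$. For each $\sigma$, group the angles into intervals $\tau$ of length $\sigma$ with centers $\theta_\tau$, and put $W_\tau=W_{\theta_\tau,\sigma}$. If $\theta\in\tau$ and $\tilde\theta\in\tilde\tau$, then
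\[
W_{\tilde\theta,\sigma}\lesssim W_{\tilde\tau}*W_{\tilde\tau}\lesssim\jb{d/\sigma}^4\,W_\tau*W_{\tilde\tau}.
\]
Also $W_\tau*\mu_\theta\lesssim W_\tau*|f_\theta|^2$ for $\theta\in\tau$, because $|D_\sigma\iota_{\theta_\tau}x|\lesssim|D_w\iota_\theta x|$. Schur's test in $(\tau,\tilde\tau)$ gives
\begin{equation}\label{env}
\int_B\Big(\sum_\theta|u_\theta|^2\Big)^2\lesssim\sum_\sigma\sum_{|\tau|=\sigma}\Big\|W_\tau*\sum_{\theta\in\tau}|f_\theta|^2\Big\|_2^2 .
\end{equation}

Let $\pi_\tau$ be a smooth cutoff adapted to a fixed enlargement of the sector over $\tau$, equal to $1$ on $\supp\pi_\theta$ for $\theta\in\tau$. In the variables dual to $D_\sigma\iota_{\theta_\tau}x$, the symbols $\pi_\theta$, $\theta\in\tau$, have bounded derivatives and boundedly overlapping supports. Hence $(g_\theta)\mapsto\sum_{\theta\in\tau}\pi_\theta g_\theta$ is bounded from $\ell^2(H^2)$ to the Sobolev space $H^2$ in these variables. By Plancherel's theorem, duality and translation invariance,
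\[
W_\tau*\sum_{\theta\in\tau}|f_\theta|^2\lesssim W_\tau*|\pi_\tau(D)f|^2 .
\]
So each $\sigma$ contributes $\lesssim\sum_\tau\|\pi_\tau(D)f\|_4^4\lesssim\|f\|_4^4$ to \eqref{env}, again by interpolation between $L^2$ and $L^\infty$. There are $O(\log N)$ values of $\sigma$. This proves \eqref{kak} and Theorem \ref{thm:ls}. \qed

\begin{thebibliography}{99}

\bibitem{BV} P. B\'egout and A. Vargas, \emph{Mass concentration phenomena for the $L^2$-critical nonlinear Schr\"odinger equation}, Trans. Amer. Math. Soc. \textbf{359} (2007).

\bibitem{BHS} D. Beltran, J. Hickman and C. D. Sogge, \emph{Sharp local smoothing estimates for Fourier integral operators}, arXiv:1812.11616.

\bibitem{B} J. Bourgain, \emph{Estimates for cone multipliers}, Geometric aspects of functional analysis, Oper. Theory Adv. Appl. \textbf{77}, Birkh\"auser, 1995.

\bibitem{CDW} A. Cushman, C. Demeter and S. Wu, \emph{Diameter-free reverse inequalities and superorthogonality}, arXiv:2609.13105.

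\bibitem{G} S. Gan, \emph{Small cap square function estimates}, arXiv:2304.02816.

\bibitem{GLMX} C. Gao, B. Liu, C. Miao and Y. Xi, \emph{Square function estimates and local smoothing for Fourier integral operators}, arXiv:2010.14390.

\bibitem{GS} G. Garrig\'os and A. Seeger, \emph{On plate decompositions of cone multipliers}, Proc. Edinb. Math. Soc. \textbf{52} (2009).

\bibitem{GWZ} L. Guth, H. Wang and R. Zhang, \emph{A sharp square function estimate for the cone in $\R^3$}, Ann. of Math. \textbf{192} (2020).

\bibitem{L} J. Lee, \emph{A trilinear approach to square function and local smoothing estimates for the wave operator}, arXiv:1607.08426.

\bibitem{M} G. Mockenhaupt, \emph{A note on the cone multiplier}, Proc. Amer. Math. Soc. \textbf{117} (1993).

\bibitem{MSS} G. Mockenhaupt, A. Seeger and C. D. Sogge, \emph{Local smoothing of Fourier integral operators and Carleson--Sj\"olin estimates}, J. Amer. Math. Soc. \textbf{6} (1993).

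\bibitem{TV} T. Tao and A. Vargas, \emph{A bilinear approach to cone multipliers. II. Applications}, Geom. Funct. Anal. \textbf{10} (2000).

\bibitem{T} F. Temur, \emph{The square function estimates for cones in arbitrary dimensions and elliptic quadrics}, arXiv:2611.07085.

\bibitem{XW} X. Wang, \emph{OpenAI's proof of the local smoothing conjecture: a harmonic analytic perspective}, arXiv:2611.30274.

\bibitem{W} T. Wolff, \emph{Local smoothing type estimates on $L^p$ for large $p$}, Geom. Funct. Anal. \textbf{10} (2000).

\end{thebibliography}

\end{document}
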